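\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{es}[Def]{Example}
\newtheorem{as}[Def]{Assumption}
\newtheorem*{def:closed}{Definition~\ref{closed}}
\theoremstyle{remark}
\newtheorem{obs}[Def]{Remark}
\newtheorem{nota}[Def]{Notation}
\theoremstyle{plain}
\newtheorem{prop}[Def]{Proposition}
\newtheorem{lema}[Def]{Lemma}
\newtheorem{cor}[Def]{Corollary}
\newtheorem{teo}[Def]{Theorem}
\newtheorem*{teo:modules}{Theorem~\ref{modules}}
\newtheorem*{teo:embedding}{Theorem~\ref{embedding}}
\newtheorem*{teo:main}{Theorem~\ref{main}}

\newcommand{\C}{\mathcal C}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\SSS}{\mathcal S}
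\newcommand{\T}{\mathcal T}
\newcommand{\D}{\mathbf D}
\newcommand{\Set}{\mathbf{Set}}
\newcommand{\op}{^{\mathrm{op}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Filt}{Filt}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\colim}{colim}

\title{On localizing subcategories and Vop\v{e}nka's principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Casacuberta, Guti\'errez, and Rosick\'y deduced from Vop\v{e}nka's principle that, in a triangulated category with a combinatorial model, localizing subcategories are coreflective and correspond bijectively to colocalizing ones. We prove that each of these two conclusions is equivalent to Vop\v{e}nka's principle, already for the derived category of the projective line; so neither is provable in ZFC. The proof involves: (1) the linearization of weights which are flat for countable limits, (2) a full embedding of modules into sheaves on a complete curve, and (3) a transfinite form of Ringel's simplification.
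\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The question of whether every localizing subcategory of a stable homotopy category is the kernel of a localization goes back to Hovey, Palmieri, and Strickland \cite{HPS97}; we take it in the form stated in \cite{CGR14}. A related problem, left open in \cite{HPS97} and by Neeman \cite{Nee11} for well generated categories, is whether orthogonality gives a bijection between localizing and colocalizing subcategories. A positive answer to either would force every localizing subcategory to have the following property.

\begin{def:closed}
A localizing subcategory $\LL$ of a triangulated category is {\em closed} if $\LL={}^\perp(\LL^\perp)$.
\end{def:closed}

Both answers are positive for the derived category of a commutative noetherian ring \cite{Nee92,Nee11}. Casacuberta, Guti\'errez, and Rosick\'y \cite{CGR14} proved that they are positive for every triangulated category with a combinatorial model, provided that Vop\v{e}nka's principle holds. This is a very strong large cardinal axiom, and it remained to decide whether it is needed.

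The closest negative results that we know of are of two kinds. Localizing subcategories which are not coreflective were found by Casacuberta and Neeman \cite{CN09} and by Modoi and \v{S}\v{t}ov\'i\v{c}ek \cite{MS12}, but in triangulated categories that are not well generated. For abelian groups, Prze\'zdziecki \cite{Prz14} showed that reflectivity of limit-closed subcategories requires large cardinals, and Cox \cite{Cox24} that Vop\v{e}nka's principle holds if all torsion classes are singly generated. The classes occurring there need not be closed under kernels, cokernels, and extensions at the same time, and this is the difficulty in the triangulated case.

We show that Vop\v{e}nka's principle is exactly what is needed. The argument has three parts, dealing with modules, sheaves, and complexes.

\vspace{7pt}
\noindent{\bf\underline{Part 1}.}
We start (Section~\ref{flat}) with two constructions, which can be phrased in the language of sound classes of limits \cite{ABLR02} developed by Tendas in \cite{Ten24}: an object of a locally $\Phi$-presentable category is a $\Phi$-flat weight, the class $\Phi$ can be enlarged at will, and it comes with a notion of $\Phi$-ary operation. Both constructions fit a classical instance of this, where $\Phi$ is raised from finite to countable limits.

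First, once the index has been raised, changing the base of enrichment from sets to vector spaces creates no morphisms between flat weights except linear combinations of the old ones. This is in essence the mechanism of \cite{Prz14,GP14}, and it turns rigid classes of graphs into rigid classes of modules. Second, a single operation of countable arity can make an arbitrarily large module behave, along suitable chains of submodules, as if it were finitely generated. We call such modules {\em tight} (Definition~\ref{tight}). With $\Lambda$ a free algebra on countably many generators over a field $k$, one of which is named $t$, we obtain:

\begin{teo:modules}
If Vop\v{e}nka's principle fails, there are tight $\Lambda$-modules $V_\alpha$, indexed by all ordinals, such that $tV_\alpha=0$, $\dim V_\alpha\geq|\alpha|$, $\End(V_\alpha)=k$, and $\Hom(V_\alpha,V_\beta)=0$ for $\alpha\neq\beta$.
\end{teo:modules}

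\vspace{7pt}
\noindent{\bf\underline{Part 2}.}
Next (Section~\ref{curve}) we move these modules to a complete curve $C$ with field of constants $k$, by means of an explicit functor $E$.

\begin{teo:embedding}
The functor $E\colon\Mod\Lambda\to\QCoh(C)$ is exact and fully faithful.
\end{teo:embedding}

For the Kronecker algebra, an embedding of this kind is due to Ringel \cite{Rin99}. The additional point for us is that tightness survives the embedding (Proposition~\ref{transfer}).

\vspace{7pt}
\noindent{\bf\underline{Part 3}.}
Finally (Section~\ref{localizing}), tightness is used to show that the transfinite extensions of our sheaves are closed under kernels and cokernels, and so define a localizing subcategory whose objects we control. Let $X$ be a noetherian scheme having a complete curve as a closed subscheme, for instance $X=\mathbb P^1_k$, and let $\D(X)$ be its derived category of quasi-coherent sheaves.

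\begin{teo:main}
The following are equivalent:
\begin{enumerate}\setlength\itemsep{0.25em}
\item Vop\v{e}nka's principle holds;
\item every localizing subcategory of $\D(X)$ is generated by a set;
\item every localizing subcategory of $\D(X)$ is coreflective;
\item every localizing subcategory of $\D(X)$ is the kernel of a localization;
\item every localizing subcategory of $\D(X)$ is closed;
\item $\LL\mapsto\LL^\perp$ is a bijection from the localizing to the colocalizing subcategories of $\D(X)$.
\end{enumerate}
\end{teo:main}

That (1) implies the other conditions is due to \cite{CGR14}; the converses are our contribution. Since $\D(\mathbb P^1_k)$ is a compactly generated stable homotopy category in the sense of \cite{HPS97} (see \cite{AJPV08}), this settles both of the problems above for categories with combinatorial models. Our subcategories are not tensor ideals, and so the special case of spectra is not decided here (Remark~\ref{limits}).

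\section{Background}

We work in G\"odel--Bernays set theory with global choice, which is conservative over ZFC. A {\em graph} is a set with a binary relation, and a homomorphism is a function preserving the relation. A class of graphs is {\em rigid} if the only homomorphisms between its members are the identities. {\em Vop\v{e}nka's principle} says that no proper class of graphs is rigid; see \cite[Chapter~6]{AR94}. In contrast:

\begin{teo}[\cite{VPH65}]\label{vph}
Every set carries a binary relation whose only endomorphism is the identity.
\end{teo}

Throughout, $\Phi$ is the sound class of countable limits, with $\Set$ as base of enrichment. A weight $F\colon\C\op\to\Set$ is {\em $\Phi$-flat} if $F$-weighted colimits commute with countable limits in $\Set$. Equivalently, $F$ is a colimit of representables indexed by a {\em countably directed} poset, one in which every countable subset has an upper bound; this is the description that we shall use. By soundness, if $\K$ is locally $\Phi$-presentable and $H\colon\K_\Phi\hookrightarrow\K$ is the inclusion of the $\Phi$-presentable objects, then $A\mapsto\K(H-,A)$ identifies $\K$ with the $\Phi$-flat weights on $\K_\Phi$ \cite[Section~3.2]{Ten24}. This applies in particular to locally finitely presentable categories.

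Let $\T$ be a triangulated category with products and coproducts. A full replete triangulated subcategory is {\em localizing} if it is closed under coproducts, {\em colocalizing} if it is closed under products, and {\em coreflective} if its inclusion has a right adjoint. A {\em localization} is an exact functor $L\colon\T\to\T$ with a natural transformation $\eta\colon1\to L$ for which $L\eta=\eta L$ is invertible. For a triangulated subcategory $\LL$ put
$$\LL^\perp=\{Y\mid \T(Z,Y)=0\text{ for all }Z\in\LL\},\qquad {}^\perp\LL=\{Y\mid \T(Y,Z)=0\text{ for all }Z\in\LL\}.$$
The first is colocalizing and the second is localizing.

\begin{Def}\label{closed}
A localizing subcategory $\LL$ of a triangulated category is {\em closed} if $\LL={}^\perp(\LL^\perp)$.
\end{Def}

\begin{prop}\label{standard}
Let $\LL$ be a localizing subcategory of the derived category $\D(\G)$ of a Grothendieck category $\G$.
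\begin{enumerate}\setlength\itemsep{0.25em}
\item If $\LL$ is generated by a set, then it is coreflective \textnormal{(\cite{AJS00}; see also \cite[Section~7]{Kra10})}.
\item $\LL$ is coreflective if and only if it is the kernel of a localization, and in that case it is closed \textnormal{(\cite[Section~4.9]{Kra10})}.
\end{enumerate}
\end{prop}

\begin{teo}[\cite{CGR14}]\label{cgr}
Assume Vop\v{e}nka's principle, and let $\T$ be the homotopy category of a stable combinatorial model category. Then every localizing subcategory of $\T$ is singly generated and coreflective, every colocalizing subcategory is reflective, and $\LL\mapsto\LL^\perp$ is a bijection between the two kinds of subcategories.
\end{teo}

The theorem applies to $\D(\G)$, since the injective model structure on complexes is stable and combinatorial \cite{Bek00}.

A well-ordered increasing chain of subobjects is {\em continuous} if the term at each limit ordinal is the union of the earlier ones. We shall often use that, in a Grothendieck category, inverse images preserve unions of chains.

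\section{Rigidity and flatness}\label{flat}

In this section we pass from rigid graphs to rigid modules over a fixed field $k$. Section~\ref{linear} recasts, in terms of flat weights, an argument of Prze\'zdziecki and G\"obel \cite{Prz14,GP14}; we give the proofs since we need a version with only countably many operators. Tightness is introduced in Section~\ref{tightness}.

\subsection{Linearizing flat weights}\label{linear}

Write $k[S]$ for the vector space with basis $S$. The support of $a\in k[S]$ is the finite set $\supp a$ of basis elements having nonzero coefficient in $a$.

\begin{lema}\label{limit}
Let $D$ be a countably directed poset and $S\colon D\op\to\Set$ a diagram. The comparison $k[\lim_d S_d]\to\lim_d k[S_d]$ is bijective.
\end{lema}
\begin{proof}
Finitely many distinct elements of $\lim S_d$ have distinct images in some $S_d$, so the comparison is injective.

Let $(a_d)$ be a compatible family and put $n_d=|\supp a_d|$. If $d\leq d'$, the image of $\supp a_{d'}$ in $S_d$ contains $\supp a_d$; hence $n_d\leq n_{d'}$. Since countable subsets of $D$ have upper bounds, the $n_d$ are bounded, and attain their maximum at some $d_0$. For $d_0\leq d\leq d'$ the map $S_{d'}\to S_d$ must then restrict to a bijection $\supp a_{d'}\to\supp a_d$, which preserves coefficients. Thus each element of $\supp a_{d_0}$ lifts through the supports to an element of $\lim S_d$. The combination of these lifts with the coefficients of $a_{d_0}$ is sent to $(a_d)$.
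\end{proof}

\begin{prop}\label{basechange}
Let $\C$ be small and $F,G\colon\C\op\to\Set$ be weights, with $F$ being $\Phi$-flat. Then the canonical map
$$k[\Nat(F,G)]\longrightarrow\Nat(k[F],k[G]),$$
into the space of linear natural transformations, is bijective.
\end{prop}
\begin{proof}
Write $F\cong\colim_d\C(-,C_d)$ over a countably directed poset. By Yoneda the map in question is the comparison $k[\lim_d GC_d]\to\lim_d k[GC_d]$.
\end{proof}

Hence, for a locally $\Phi$-presentable $\K$, the free $k$-linear category on $\K$ embeds fully into the linear presheaves on $\K_\Phi$.

\begin{obs}
Raising the index is necessary even for $\K=\Set$. With finite sets in place of countable ones, the linear transformations between the weights associated with $\omega$ and $2$ form the space $\lim_n k[2^n]$. If $\chi_m$ is the characteristic function of $\{m\}$, then $\sum_m([\chi_m]-[0])$ defines an element of this limit whose supports are unbounded, and which therefore is not in $k[2^\omega]$.
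\end{obs}

By a {\em structure} we mean an infinite set $A$ with four binary relations $R_1,\dots,R_4$; homomorphisms are the functions preserving each of them. On the space $L(A):=k[A^\omega]$ consider the operators given on a sequence $a\in A^\omega$ by
$$u^*(a)=a\circ u,\qquad r_i(a)=\begin{cases}a&\text{if }(a_0,a_1)\in R_i,\\0&\text{otherwise,}\end{cases}$$
where $u\colon\omega\to\omega$ and $1\leq i\leq4$. A function $\varphi\colon A\to A'$ induces $\varphi_*\colon L(A)\to L(A')$ by composition.

\begin{cor}\label{almostfull}
Let $f\colon L(A)\to L(A')$ be a linear map commuting with $r_1,\dots,r_4$ and with $u^*$ for every eventually constant $u$. Then $f$ is a linear combination of maps $\varphi_*$ with $\varphi\colon A\to A'$ a homomorphism.
\end{cor}
\begin{proof}
Let $\tau_n(i)=\min(i,n)$. For any $u\colon\omega\to\omega$, both $\tau_n$ and $u\tau_n$ are eventually constant, so that
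$$\tau_n^*fu^*=f(u\tau_n)^*=(u\tau_n)^*f=\tau_n^*u^*f.$$
The $\tau_n^*$ are jointly injective, because finitely many distinct sequences have distinct truncations for large $n$. Thus $f$ commutes with every $u^*$.

Regard $A^\omega$ as a weight on the monoid of all functions $\omega\to\omega$. It is the countably directed union of the $B^\omega$, with $B\subseteq A$ countably infinite, and each of these is representable; so $A^\omega$ is $\Phi$-flat. Moreover, every equivariant $g\colon A^\omega\to(A')^\omega$ is composition with a function $\varphi\colon A\to A'$. Indeed, equivariance for constant $u$ shows first that $g$ sends constant sequences to constant sequences, which defines $\varphi$, and then that $g(a)_n=\varphi(a_n)$. By Proposition~\ref{basechange} we can write $f=\sum_{j=1}^m c_j(\varphi_j)_*$ with the $\varphi_j$ distinct and the $c_j$ nonzero.

Given $(a_0,a_1)\in R_i$, extend it to a sequence $a$ for which the $\varphi_j\circ a$ are pairwise distinct. Since $r_i$ fixes $a$, it fixes $f(a)=\sum_jc_j(\varphi_j\circ a)$, and hence each $\varphi_j\circ a$. So every $\varphi_j$ preserves $R_i$.
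\end{proof}

\subsection{Tight modules}\label{tightness}

\begin{nota}
Let $\Sigma$ be the countable set of symbols
$$u^*\ \ (u\colon\omega\to\omega\text{ eventually constant}),\qquad r_1,\dots,r_4,\qquad p_n\ \ (n\in\omega),\qquad s,\qquad t,$$
and let $\Lambda$ be the free associative $k$-algebra on $\Sigma$. A {\em module} is a left $\Lambda$-module; that is, a vector space with one endomorphism for each symbol.
\end{nota}

\begin{Def}\label{tight}
A module $V$ is {\em separated} if $\bigcap_n\ker p_n=0$. A submodule $U\subseteq V$ is {\em saturated} if $V/U$ is separated; that is, if $v\in U$ whenever $p_nv\in U$ for all $n$. We say that $V$ is {\em tight} if it is nonzero and separated, and every chain of saturated submodules with union $V$ has $V$ as a member.
\end{Def}

On a separated module, $(p_nv)_n\mapsto v$ is a partial operation of countable arity, and the saturated submodules are those closed under it. To produce tight modules we need a linear form of the $\omega$-J\'onsson functions of Erd\H{o}s and Hajnal \cite{EH66}; the proof follows the one given by Kunen \cite{Kun71}. Call an infinite cardinal $\lambda$ {\em suitable} if $\lambda^{\aleph_0}=2^\lambda$. Strong limit cardinals of countable cofinality are suitable, so there are arbitrarily large ones.

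\begin{lema}\label{jonsson}
Let $\lambda$ be suitable and $L$ be a vector space with a basis $B$ of cardinality $2^\lambda$. There is a linear map $\sigma\colon L^\omega\to L$ such that $B\subseteq\sigma(D^\omega)$ for every $D\subseteq B$ of cardinality $\lambda$.
\end{lema}
\begin{proof}
For each such $D$ the set $D^\omega$ contains $2^\lambda$ linearly independent elements of $L^\omega$. To see this, choose an injection $\iota\colon\lambda^{<\omega}\to D$ and consider the sequences $(\iota(h|_n))_{n\in\omega}$ for $h\in\lambda^\omega$. Finitely many of them have pairwise distinct basis vectors as their $n$-th entries, once $n$ is large.

There are $2^\lambda$ pairs $(D,b)$ with $D$ as above and $b\in B$; list them as $(D_\xi,b_\xi)$ for $\xi<2^\lambda$. By the previous paragraph we can recursively pick $z_\xi\in D_\xi^\omega$ outside the span of $\{z_\zeta\mid\zeta<\xi\}$. Put $\sigma(z_\xi)=b_\xi$ and extend to a linear map.
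\end{proof}

Let $A$ be a structure of cardinality $2^\lambda$, with $\lambda$ suitable. The basis $B=A^\omega$ of $L=L(A)$ has cardinality $2^\lambda$; choose $\sigma$ as in the lemma. We make
$$V(A):=L\oplus L^\omega$$
into a module as follows. The symbols $u^*$ and $r_i$ act on $L$ as before and annihilate $L^\omega$, while
$$p_0(v,z)=(v,0),\qquad p_{n+1}(v,z)=(z_n,0),\qquad s(v,z)=(\sigma z,0),\qquad t=0.$$

\begin{prop}\label{VA}
Let $A$ and $A'$ be structures whose cardinalities have the form above. Then:
\begin{enumerate}\setlength\itemsep{0.25em}
\item $V(A)$ is tight;
\item if there is no homomorphism $A\to A'$, then $\Hom(V(A),V(A'))=0$;
\item if the identity is the only endomorphism of $A$, then $\End(V(A))=k$.
\end{enumerate}
\end{prop}
\begin{proof}
(1). The module is visibly nonzero and separated. Let $U$ be a saturated submodule containing a subset $D\subseteq B$ of cardinality $\lambda$. For $z\in D^\omega$ all the $p_n(0,z)$ lie in $U$; hence so do $(0,z)$ and $(\sigma z,0)$. Therefore $U$ contains $B$, and so $L$. As every $p_n$ takes values in $L$, it follows that $U=V(A)$.

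Suppose now that $V(A)$ is the union of a chain of proper saturated submodules. Intersecting with $B$ we obtain a chain of sets, each of cardinality less than $\lambda$, with union $B$. Fix $D\subseteq B$ of cardinality $\lambda$, and choose at most $\lambda$ members of this chain which cover $D$. No member contains $D$, so every member is contained in one of the chosen ones. This gives $|B|\leq\lambda$, a contradiction.

(2) and (3). A morphism $f\colon V(A)\to V(A')$ commutes with $p_0$, and so restricts to a map $L(A)\to L(A')$. This restriction determines $f$, since $p_nf=fp_n$, the $p_n$ take values in $L(A)$, and $V(A')$ is separated. Now apply Corollary~\ref{almostfull}.
\end{proof}

\begin{teo}\label{modules}
If Vop\v{e}nka's principle fails, there are tight $\Lambda$-modules $V_\alpha$, indexed by all ordinals, such that $tV_\alpha=0$, $\dim V_\alpha\geq|\alpha|$, $\End(V_\alpha)=k$, and $\Hom(V_\alpha,V_\beta)=0$ for $\alpha\neq\beta$.
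\end{teo}
\begin{proof}
Enumerate a rigid proper class of graphs as $(G_\alpha)$, without repetitions. For each $\alpha$ choose a suitable $\lambda\geq|G_\alpha|+|\alpha|$ and, by Theorem~\ref{vph}, a graph $H_\alpha$ of cardinality $2^\lambda$ with no endomorphism other than the identity. Let $A_\alpha$ be the set $G_\alpha\sqcup H_\alpha$ with the following relations: that of $G_\alpha$, that of $H_\alpha$, the diagonal of $G_\alpha$, and the diagonal of $H_\alpha$. A homomorphism $A_\alpha\to A_\beta$ is a pair of homomorphisms $G_\alpha\to G_\beta$ and $H_\alpha\to H_\beta$; so it exists only for $\alpha=\beta$, and is then the identity. Take $V_\alpha=V(A_\alpha)$ and use Proposition~\ref{VA}.
\end{proof}

The symbol $t$ has been kept free in order to build extensions. Given modules as in the theorem, an ordinal $\alpha>0$, and a linear map $e\colon V_0\to V_\alpha$, let $M_e$ be the space $V_\alpha\oplus V_0$ on which $t(v,w)=(ew,0)$ and all other symbols act componentwise. There is an exact sequence of modules
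\begin{equation}\label{extension}
0\longrightarrow V_\alpha\longrightarrow M_e\longrightarrow V_0\longrightarrow0,
\end{equation}
and the Baer sum of the sequences for $e,e'\colon V_0\to V_\alpha$ is the sequence for $e+e'$.

\begin{prop}\label{Me}
Let $e\colon V_0\to V_\alpha$ and $e'\colon V_0\to V_\beta$ be nonzero linear maps, with $\alpha,\beta>0$. Then:
\begin{enumerate}\setlength\itemsep{0.25em}
\item $M_e$ is tight;
\item every nonzero morphism $M_e\to M_{e'}$ is invertible;
\item every morphism $M_e\to V_0$ vanishes on $V_\alpha$.
\end{enumerate}
\end{prop}
\begin{proof}
(1). The $p_n$ act componentwise, so $M_e$ is separated. If $U\subseteq M_e$ is a saturated submodule, its intersections with the two summands are saturated submodules of $V_\alpha$ and of $V_0$ (recall that $t$ is zero on these two modules). Hence a chain of saturated submodules with union $M_e$ has a member containing both summands.

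(2). A morphism $f$ commutes with the symbols other than $t$, so its four matrix components are morphisms between modules of the form $V_\gamma$. If $\alpha\neq\beta$, then $f(v,w)=(0,bw)$ for a scalar $b$, and commutation with $t$ gives $be'=0$; thus $f=0$. If $\alpha=\beta$, then $f(v,w)=(av,bw)$ with $ae=be'$, so that $a$ and $b$ are both zero or both nonzero.

(3). This holds since $\Hom(V_\alpha,V_0)=0$.
\end{proof}

\section{Rigidity and sheaves on a curve}\label{curve}

Here we encode modules as torsion-free sheaves. Operators are replaced by their graphs, and a subspace is recorded by allowing poles in its direction at infinitely many points. Both devices are familiar from the theory of torsion-free abelian groups; compare also \cite{Rin99}.

\begin{as}
In this section $C$ is a {\em complete curve}: an integral scheme of dimension one, proper over a field. We take $k$ to be the field $H^0(C,\OO_C)$, and all tensor products are over $k$.
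\end{as}

Let $K$ be the function field of $C$. The generic stalk of a quasi-coherent sheaf $F$ is denoted by $F_K$, and $F$ is {\em torsion-free} if every $F_x\to F_K$ is injective. Subsheaves are always quasi-coherent. The curve has infinitely many regular closed points $x$, and for each of them we fix a uniformizer $\pi_x\in\OO_x$.

Let $I=\{\mathsf h,\mathsf v,1\}\sqcup\Sigma$. To a module $V$ we associate the space $W=V\oplus V$ and its subspaces
$$W_{\mathsf h}=V\oplus0,\qquad W_{\mathsf v}=0\oplus V,\qquad W_T=\{(v,Tv)\mid v\in V\}\quad(T\in\{1\}\sqcup\Sigma).$$
For a second module $V'$ we write $W'$ and $W'_i$. Since $I$ is countable, we can fix pairwise disjoint infinite sets $P_i$, for $i\in I$, of regular closed points of $C$.

\begin{Def}
For a module $V$, let
$$E(V):=W\otimes\OO_C+\sum_{i\in I}\sum_{x\in P_i}W_i\otimes\OO_C(x),$$
the sum being taken inside the constant sheaf $W\otimes K$.
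\end{Def}

This is a torsion-free quasi-coherent sheaf, functorial in $V$. Its generic stalk is $W\otimes K$, and at a closed point
\begin{equation}\label{stalk}
E(V)_x=\begin{cases}W\otimes\OO_x+W_i\otimes\pi_x^{-1}\OO_x&\text{if }x\in P_i,\\ W\otimes\OO_x&\text{if $x$ lies in no }P_i.\end{cases}
\end{equation}

\begin{lema}\label{divisible}
Let $i\in I$. Every element of $W_i$ lies in $\pi_xE(V)_x$ for all $x\in P_i$. Conversely, if $y\in W\otimes K$ lies in $\pi_xE(V)_x$ for all $x\in P_i$, then $y\in W_i\otimes K$.
\end{lema}
\begin{proof}
The first claim is clear from (\ref{stalk}). For the second, the image of $y$ in $(W/W_i)\otimes K$ lies in $(W/W_i)\otimes\pi_x\OO_x$ for each $x\in P_i$. Its coordinates in a basis of $W/W_i$ are thus rational functions with infinitely many zeros, and so they vanish.
\end{proof}

\begin{teo}\label{embedding}
The functor $E\colon\Mod\Lambda\to\QCoh(C)$ is exact and fully faithful.
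\end{teo}
\begin{proof}
The spaces $W$ and $W_i$ are exact functors of $V$. For $x\in P_i$ the stalk $E(V)_x$ is naturally an extension of $W_i\otimes(\pi_x^{-1}\OO_x/\OO_x)$ by $W\otimes\OO_x$. It follows that all stalks are exact functors of $V$, so that $E$ is exact. Faithfulness is seen on the generic stalk.

A morphism $E(V)\to E(V')$ is determined by its generic stalk, which is a $K$-linear map $\varphi\colon W\otimes K\to W'\otimes K$ sending each $E(V)_x$ into $E(V')_x$. By Lemma~\ref{divisible} we have $\varphi(W_i)\subseteq W_i'\otimes K$ for all $i$. Taking $i=\mathsf h,\mathsf v,1$ gives $\varphi=\psi\oplus\psi$ for some $\psi\colon V\otimes K\to V'\otimes K$, and taking $i\in\Sigma$ shows that $\psi$ commutes with the action of $\Lambda$.

It remains to prove that $\psi(V)\subseteq V'$. Let $v\in V$ and let $x$ be a closed point; both $(\psi v,0)$ and $(0,\psi v)$ lie in $E(V')_x$. If $x$ is in no $P_i$, this says that $\psi v\in V'\otimes\OO_x$. If $x\in P_i$, the images of these two elements in $(W'/W_i')\otimes K$ lie in $(W'/W_i')\otimes\OO_x$. At least one of the two summands of $W'$ maps isomorphically onto $W'/W'_i$, so again $\psi v\in V'\otimes\OO_x$. Since $\bigcap_x\OO_x=k$, we conclude that $\psi v\in V'$.
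\end{proof}

A subsheaf of $E(V)$ need not come from a submodule of $V$. Nevertheless, those which concern us give rise to saturated submodules.

\begin{prop}\label{transfer}
Let $V$ be tight, and let $(F_\xi)_{\xi<\delta}$ be a continuous chain of subsheaves with union $E(V)$. Suppose that each quotient $F_{\xi+1}/F_\xi$ embeds into $E(V')$ for some separated module $V'$, depending on $\xi$. Then $F_\xi=E(V)$ for some $\xi<\delta$.
\end{prop}
\begin{proof}
Call $J\subseteq I$ {\em thin} if $\bigcap_{i\in J}W'_i=0$ for every separated module $V'$. The following sets are thin:
$$\{\mathsf v,T\}\ \text{ for }T\in\{1\}\sqcup\Sigma,\qquad\{\mathsf h,1\},\qquad\{\mathsf h\}\cup\{p_n\mid n\in\omega\}.$$

Fix $\xi$, and put $Q=E(V)/F_\xi$ and $Q_\zeta=F_\zeta/F_\xi$ for $\xi\leq\zeta<\delta$. The successive quotients of this continuous chain are torsion-free; hence so are $Q$ and all the $Q/Q_\zeta$.

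We claim that, for a thin $J$, an element $y\in Q_K$ lying in $\pi_xQ_x$ for all $x\in\bigcup_{i\in J}P_i$ is zero. Suppose not. By continuity, the first index at which $y$ appears in the generic stalks of the chain is a successor $\zeta+1$ with $\zeta\geq\xi$. Because $Q/Q_{\zeta+1}$ is torsion-free, for all the $x$ in question we have
$$\pi_x^{-1}y\in Q_x\cap(Q_{\zeta+1})_K=(Q_{\zeta+1})_x.$$
The image $y'$ of $y$ under $Q_{\zeta+1}\to Q_{\zeta+1}/Q_\zeta\hookrightarrow E(V')$ is therefore nonzero and lies in $\pi_xE(V')_x$ for all these $x$. But then Lemma~\ref{divisible} gives
$$y'\in\bigcap_{i\in J}(W'_i\otimes K)=\Big(\bigcap_{i\in J}W_i'\Big)\otimes K=0,$$
and the claim is proved.

Let $N$ be the kernel of $W\to W\otimes K\to Q_K$. If $w\in W_i+N$, then the image of $w$ in $Q_K$ lies in $\pi_xQ_x$ for all $x\in P_i$, by Lemma~\ref{divisible}. So the claim implies that
\begin{equation}\label{thin}
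\bigcap_{i\in J}(W_i+N)=N\qquad\text{for every thin }J.
\end{equation}
Define $U_\xi=\{v\in V\mid(v,0)\in N\}$, and apply (\ref{thin}) to the three kinds of thin sets above.
\begin{itemize}\setlength\itemsep{0.25em}
\item If $v\in U_\xi$ and $T\in\{1\}\sqcup\Sigma$, then $(0,Tv)=(v,Tv)-(v,0)$ lies in $W_{\mathsf v}$ and in $W_T+N$. Hence $(0,Tv)\in N$.
\item If $(0,v)\in N$, then $(v,0)=(v,v)-(0,v)$ lies in $W_{\mathsf h}$ and in $W_1+N$. Hence $v\in U_\xi$. With the previous point, this shows that $U_\xi$ is a submodule and that $U_\xi\oplus U_\xi\subseteq N$.
\item If $p_nv\in U_\xi$ for all $n$, then $(v,0)=(v,p_nv)-(0,p_nv)$ lies in $W_{\mathsf h}$ and in every $W_{p_n}+N$. Hence $v\in U_\xi$, and $U_\xi$ is saturated.
\end{itemize}

Now let $\xi$ vary. The $U_\xi$ form a chain, whose union is $V$ since the $(F_\xi)_K$ have union $W\otimes K$. By tightness $U_\xi=V$ for some $\xi$. For this index $N=W$, and so $Q_K=0$. As $Q$ is torsion-free, it follows that $Q=0$.
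\end{proof}

\section{Rigidity and localizing subcategories}\label{localizing}

Ringel's process of simplification \cite{Rin76} starts from a family of objects in which every nonzero morphism is invertible, and shows that their finite extensions form an exact abelian subcategory. To obtain a localizing subcategory we need coproducts as well, and hence transfinite extensions. Section~\ref{simplification} gives a condition under which the process still works, and Section~\ref{characterization} applies it to the sheaves constructed above.

\subsection{Transfinite simplification}\label{simplification}

Let $\G$ be a Grothendieck category and $\SSS$ a class of objects. An {\em $\SSS$-filtration} of $Y\in\G$ is a continuous chain $(Y_\eta)_{\eta\leq\delta}$ of subobjects, from $Y_0=0$ to $Y_\delta=Y$, in which every $\gr_\eta Y:=Y_{\eta+1}/Y_\eta$ is zero or isomorphic to a member of $\SSS$. We write $\Filt(\SSS)$ for the full subcategory of the objects which admit one.

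\begin{Def}\label{simplifying}
A class $\SSS$ of nonzero objects of $\G$ is {\em simplifying} if:
\begin{enumerate}\setlength\itemsep{0.25em}
\item[(a)] every nonzero morphism between members of $\SSS$ is invertible;
\item[(b)] no member of $\SSS$ is the union of a continuous chain $(F_\xi)_{\xi<\delta}$ of proper subobjects in which every $F_{\xi+1}/F_\xi$ embeds into a member of $\SSS$.
\end{enumerate}
\end{Def}

\begin{lema}\label{leading}
Let $\SSS$ be simplifying, $(Y_\eta)$ an $\SSS$-filtration of $Y$, and $g\colon S\to Y$ a nonzero morphism with $S\in\SSS$. There is $\eta$ such that $g$ factors through $Y_{\eta+1}$ and the induced map $S\to\gr_\eta Y$ is invertible. In particular $g$ is a monomorphism.
\end{lema}
\begin{proof}
Let $\gamma>0$ be least such that $g$ factors through $Y_\gamma$. If $\gamma$ were a limit ordinal, the chain $(g^{-1}Y_\xi)_{\xi<\gamma}$, whose successive quotients embed into the $\gr_\xi Y$, would contradict (b). So $\gamma=\eta+1$. The map $S\to\gr_\eta Y$ is nonzero by minimality, and thus invertible by (a).
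\end{proof}

\begin{prop}\label{wide}
If $\SSS$ is simplifying, then $\Filt(\SSS)$ is closed in $\G$ under kernels, cokernels, extensions, and coproducts.
\end{prop}
\begin{proof}
For extensions and coproducts it suffices to concatenate filtrations.

Let $Y$ have a fixed $\SSS$-filtration. A subobject $Z\subseteq Y$ and its quotient carry the continuous chains $Z\cap Y_\eta$ and $(Y_\eta+Z)/Z$, whose successive quotients fit into exact sequences
$$0\longrightarrow\gr_\eta Z\longrightarrow\gr_\eta Y\longrightarrow\gr_\eta(Y/Z)\longrightarrow0.$$
Say that $Z$ is {\em adapted} if each $\gr_\eta Z$ is either zero or the whole of $\gr_\eta Y$. In that case the two induced chains are $\SSS$-filtrations of $Z$ and of $Y/Z$. We need two properties of this notion.

(i) The union of a chain of adapted subobjects is adapted, because $Z\mapsto\gr_\eta Z$ preserves unions of chains.

(ii) Let $Z$ be adapted and $g\colon S\to Y/Z$ be nonzero, with $S\in\SSS$. Then $g$ is a monomorphism and the inverse image $Z'\subseteq Y$ of $g(S)$ is adapted. Indeed, Lemma~\ref{leading} shows that $g$ is a monomorphism, and that $\gr_\eta g(S)$ is all of $\gr_\eta(Y/Z)$ for one $\eta$ and zero for the others. Thus, for every $\eta$, each of the epimorphisms
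$$\gr_\eta Y\longrightarrow\gr_\eta(Y/Z)\longrightarrow\gr_\eta(Y/Z')$$
is invertible or has zero codomain. The same then holds for their composite.

Consider now $f\colon Y'\to Y$, where $Y'$ has an $\SSS$-filtration $(Y'_\xi)$, and the induced maps
$$f_\xi\colon\gr_\xi Y'\longrightarrow Y/f(Y'_\xi).$$
By induction on $\xi$ every $f(Y'_\xi)$ is adapted: use (i) at limit steps, and (ii) for $g=f_\xi$ at those successor steps where $f_\xi\neq0$. In particular the image of $f$ is adapted, so the cokernel of $f$ is in $\Filt(\SSS)$. By (ii) again, each $f_\xi$ is zero or a monomorphism. Since the kernel of $f_\xi$ is $\gr_\xi(\ker f)$, the subobject $\ker f\subseteq Y'$ is adapted, and so it lies in $\Filt(\SSS)$.
\end{proof}

\begin{cor}\label{LS}
If $\SSS$ is simplifying, then
$$\LL_\SSS:=\{Y\in\D(\G)\mid H^n(Y)\in\Filt(\SSS)\text{ for all }n\}$$
is a localizing subcategory of $\D(\G)$ containing $\SSS$. Every nonzero object of $\G$ which lies in $\LL_\SSS$ has a subobject isomorphic to a member of $\SSS$.
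\end{cor}
\begin{proof}
Closure under cones follows from Proposition~\ref{wide} and the long exact sequence in cohomology, and closure under coproducts from the fact that $H^n$ preserves them. For the last claim take the first nonzero term of a filtration.
\end{proof}

\subsection{Characterization theorem}\label{characterization}

\begin{as}\label{scheme}
We fix a noetherian scheme $X$ and a closed immersion $j\colon C\to X$ from a complete curve. We put $\D(X)=\D(\QCoh(X))$ and, for a module $V$ over the algebra $\Lambda$ with $k=H^0(C,\OO_C)$, we write $\widetilde V=j_*E(V)$.
\end{as}

The functor $j_*$ is exact and fully faithful, and identifies the subsheaves of $F$ with those of $j_*F$. In particular $V\mapsto\widetilde V$ is exact and fully faithful, by Theorem~\ref{embedding}.

\begin{lema}\label{tilde}
Let $\mathcal M$ be a class of tight modules such that every nonzero morphism between its members is invertible. Then $\{\widetilde V\mid V\in\mathcal M\}$ is simplifying in $\QCoh(X)$.
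\end{lema}
\begin{proof}
Condition (a) follows from full faithfulness, and (b) from Proposition~\ref{transfer}.
\end{proof}

\begin{teo}\label{main}
The following are equivalent:
\begin{enumerate}\setlength\itemsep{0.25em}
\item Vop\v{e}nka's principle holds;
\item every localizing subcategory of $\D(X)$ is generated by a set;
\item every localizing subcategory of $\D(X)$ is coreflective;
\item every localizing subcategory of $\D(X)$ is the kernel of a localization;
\item every localizing subcategory of $\D(X)$ is closed;
\item $\LL\mapsto\LL^\perp$ is a bijection from the localizing to the colocalizing subcategories of $\D(X)$.
\end{enumerate}
\end{teo}
\begin{proof}
$(1)\Rightarrow(2)$ and $(1)\Rightarrow(6)$ are given by Theorem~\ref{cgr}, and $(2)\Rightarrow(3)\Rightarrow(4)\Rightarrow(5)$ by Proposition~\ref{standard}.

$(6)\Rightarrow(5)$. The localizing subcategories $\LL$ and ${}^\perp(\LL^\perp)$ have the same right orthogonal.

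$(5)\Rightarrow(1)$. Suppose that Vop\v{e}nka's principle fails, and take modules $V_\alpha$ as in Theorem~\ref{modules}. By Proposition~\ref{Me} and Lemma~\ref{tilde} the class
$$\SSS=\{\widetilde M_e\mid\alpha>0\text{ and }e\colon V_0\to V_\alpha\text{ is linear and nonzero}\}$$
is simplifying. Let $\LL=\LL_\SSS$ be the localizing subcategory of Corollary~\ref{LS}. We show that $\widetilde V_0$ belongs to ${}^\perp(\LL^\perp)$ but not to $\LL$.

By Proposition~\ref{Me}(3) and full faithfulness, every morphism $\widetilde M_e\to\widetilde V_0$ vanishes on the nonzero subsheaf $\widetilde V_\alpha$. So no member of $\SSS$ embeds into $\widetilde V_0$, and $\widetilde V_0\notin\LL$ by Corollary~\ref{LS}.

Now let $Y\in\LL^\perp$, and put $N=\Hom(\widetilde V_0,Y)$, where morphisms are taken in $\D(X)$. Choose $\alpha>0$ with $\dim V_\alpha>|N^N|$. For each linear $e\colon V_0\to V_\alpha$ the sequence (\ref{extension}) gives a triangle
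$$\widetilde V_\alpha\longrightarrow\widetilde M_e\longrightarrow\widetilde V_0\xrightarrow{\ \partial_e\ }\widetilde V_\alpha[1],$$
and $\partial_e$ is additive in $e$ because exact functors preserve Baer sums. If $e\neq0$, then $\widetilde M_e$ and $\widetilde M_e[1]$ are in $\LL$, so that
$$\partial_e^*\colon\Hom(\widetilde V_\alpha[1],Y)\longrightarrow N$$
is bijective. There are at most $|N^N|$ bijections from a given set onto $N$, and more than $|N^N|$ nonzero maps $e$. Hence $\partial_e^*=\partial_{e'}^*$ for some $e\neq e'$. The map $\partial^*_{e-e'}$ is then both zero and bijective, which forces $N=0$. Thus $\widetilde V_0\in{}^\perp(\LL^\perp)$, and $\LL$ is not closed.
\end{proof}

\begin{cor}\label{global}
Each of the following is equivalent to Vop\v{e}nka's principle, where $\T$ ranges over the homotopy categories of all stable combinatorial model categories:
\begin{enumerate}\setlength\itemsep{0.25em}
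\item every localizing subcategory of every $\T$ is the kernel of a localization;
\item in every $\T$, orthogonality is a bijection between localizing and colocalizing subcategories.
\end{enumerate}
\end{cor}
\begin{proof}
Combine Theorem~\ref{cgr} with Theorem~\ref{main} for $X=\mathbb P^1_{\mathbb Q}$.
\end{proof}

\begin{obs}
Vop\v{e}nka's principle implies that measurable cardinals exist (see \cite{AR94}). The constructible universe, together with its definable classes, satisfies our axioms and has no measurable cardinal. In it, the subcategory $\LL$ of the proof above is therefore a definable localizing subcategory which is not closed. So, if ZFC is consistent, it proves none of the conditions (2)--(6) of Theorem~\ref{main}, even when they are restricted to definable subcategories.
\end{obs}

\subsection{Examples}

For proper schemes the theorem gives a dichotomy.

\begin{cor}
Let $X$ be any scheme proper over a commutative noetherian ring $R$. If $X$ is affine, conditions \textnormal{(2)--(6)} of Theorem~\ref{main} hold with no additional axiom. If $X$ is not affine, each of them is equivalent to Vop\v{e}nka's principle.
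\end{cor}
\begin{proof}
In the affine case, localizing subcategories are generated by sets of residue fields \cite{Nee92}, which gives (2)--(5), and (6) is proved in \cite{Nee11}. If $X$ is not affine then it is not finite over $R$, and so some fibre has positive dimension. By properness the points of $\operatorname{Spec}R$ with such a fibre form a closed set, which thus contains a closed point. The fibre over that point is a closed subscheme of $X$ and contains a complete curve, so Assumption~\ref{scheme} is satisfied.
\end{proof}

\begin{es}
The category $\D(\mathbb P^1_k)$ is equivalent to the derived category of the Kronecker algebra, the path algebra of $\bullet\rightrightarrows\bullet$, through Beilinson's tilting bundle $\OO\oplus\OO(1)$ \cite{Bei78}. Hence Vop\v{e}nka's principle is equivalent to the coreflectivity of all localizing subcategories in the derived category of one four-dimensional algebra, over any field one likes.
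\end{es}

Part of the construction needs no set-theoretic hypothesis. Krause and Stevenson \cite{KS19} classified the localizing subcategories of $\D(\mathbb P^1_k)$ which are kernels of coproduct-preserving cohomological functors to Grothendieck categories, and these form a set. There are many others:

\begin{cor}
Under Assumption~\ref{scheme}, the category $\D(X)$ has a proper class of localizing subcategories, each generated by a single sheaf.
\end{cor}
\begin{proof}
By Theorem~\ref{vph} and Proposition~\ref{VA} there are tight modules $V$ of arbitrarily large dimension with $\End(V)=k$. For each of them $\{\widetilde V\}$ is simplifying, by Lemma~\ref{tilde}. If two such sheaves generate the same localizing subcategory, then each embeds into the other by Corollary~\ref{LS}. Comparing stalks at the generic point of $C$, the two modules have the same dimension.
\end{proof}

\begin{obs}\label{limits}
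Two related questions are not settled here. The localizing tensor ideals of $\D(\mathbb P^1_k)$ are classified by subsets of $\mathbb P^1_k$ and are all coreflective \cite{AJS04}, so the subcategory constructed in Theorem~\ref{main} is not an ideal. We do not determine whether large cardinals are needed when one considers ideals only, in particular for spectra, where every localizing subcategory is an ideal. Nor do we determine the strength of the statement that all colocalizing subcategories are reflective.
\end{obs}

\end{document}
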